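\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\al}{\boldsymbol{\alpha}}
\newcommand{\be}{\boldsymbol{\beta}}
\newcommand{\CKh}{\mathit{CKh}}
\newcommand{\AKh}{\mathit{AKh}}
\newcommand{\Khr}{\widetilde{\mathit{Kh}}}
\newcommand{\BNr}{\widetilde{\mathit{BN}}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\CFL}{\mathit{CFL}}
\newcommand{\HFK}{\mathit{HFK}}
\newcommand{\HFL}{\mathit{HFL}}
\newcommand{\slk}{\mathit{sl}}

\begin{document}

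\title[Annular Khovanov Homology and Transverse Invariants]{A Spectral Sequence from Annular Khovanov Homology to Link Floer Homology and a Comparison of Transverse Invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over $\mathbb{Z}/2$, we construct a spectral sequence from the annular Khovanov homology of a link to a version of the link Floer homology of the mirror link together with its axis. Forgetting the axis gives a spectral sequence from reduced Khovanov homology to knot Floer homology. We prove that Plamenevskaya's transverse invariant $\psi$ is a permanent cycle in it and converges to the transverse invariant $\widehat{\theta}$ of Ozsv\'ath, Szab\'o and Thurston. The Bar-Natan refinement of $\psi$ converges in the same way to $\theta^{-}$. As an application, $\widehat{\theta}$ vanishes for every transverse representative of a nontrivial negative knot.
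\end{abstract}

\maketitle

\section{Introduction}

This paper compares the transverse invariant in Khovanov homology with the one in knot Floer homology. Let $\cT$ be a transverse knot in the standard contact $S^3$, with smooth type $K$ and mirror $mK$. Plamenevskaya \cite{Pl1} defined a class $\psi(\cT)$ in the reduced Khovanov homology $\Khr(K)$. Ozsv\'ath, Szab\'o and Thurston \cite{OST} defined classes $\theta^-(\cT)\in \HFK^-(mK)$ and $\widehat\theta(\cT)\in\widehat{\HFK}(mK)$. Both $\psi$ and $\widehat\theta$ vanish on stabilizations and are nonzero on quasipositive knots, and they have the same $\delta$-grading.

\begin{ques}\label{ques}
Is there a spectral sequence from $\Khr(K)$ to $\widehat{\HFK}(mK)$ in which $\psi(\cT)$ converges to $\widehat\theta(\cT)$?
\end{ques}

Spectral sequences between these groups were constructed by Dowlin \cite{Dow1} over $\mathbb{Q}$ and by Nahm \cite{Nahm} over $\mathbb{Z}/2$, and Tripp and Winkeler \cite{TW} proved that the pages of the first are invariants. These results do not identify the limit of $\psi$.

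For the Floer homology of the branched double cover, the corresponding question has been answered. Roberts \cite{Rob} refined the spectral sequence of \cite{OS1} to one starting at annular Khovanov homology, and used it to relate $\psi$ to the contact invariant (see also \cite{BP}). Xie \cite{Xie} constructed an annular spectral sequence in instanton homology. We follow Roberts' strategy, so our first result is an annular spectral sequence for link Floer homology.

We work over $\F=\mathbb{Z}/2$. Let $L$ be an $l$-component link in the complement of an unknot $U$. The link Floer complex of $m(L\cup U)$ has two variables $u_i,v_i$ for each component of $L$ and two variables for $U$. Let $\HFL^{\circ}(m(L\cup U))$ be the homology obtained by setting $u_i=v_i$ and setting both variables of $U$ to zero. Write $A$ for the Alexander grading of $U$ and $k$ for the annular grading on $\AKh(L)$.

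\begin{thm}\label{annular}
There is a spectral sequence with $E_2=\AKh(L)$ converging to $\HFL^{\circ}(m(L\cup U))$, in which $k$ corresponds to $2A$. In particular, for every integer $k$,
\[ 2^{l}\dim \AKh(L;k)\ \ge\ \dim\widehat{\HFL}(L\cup U;\,A=k/2). \]
\end{thm}

Write $h$ and $q$ for the gradings on Khovanov homology, and $M$ and $A_K$ for those on knot Floer homology. Our spectral sequences come from a descending filtration $\cF^p$ which induces $h$. We say that a class $\psi\in E_2$ with $h=0$ \emph{converges to} $\theta$ if $\theta$ is represented by a cycle in $\cF^0$ whose leading term represents $\psi$. Then $\psi$ is a permanent cycle, and its class in $E_\infty$ is the image of $\theta$ in $\cF^0/\cF^1$. This image may be zero.

Let $\psi_H(\cT)$ be the lift of $\psi(\cT)$ to the reduced Bar-Natan homology $\BNr(K)$ over $\F[H]$ (see \cite{LNS,Col}).

\begin{thm}\label{main}
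A closed braid diagram for $\cT$ gives spectral sequences
\[ \BNr(K)\Longrightarrow \HFK^-(mK),\qquad \Khr(K)\Longrightarrow\widehat{\HFK}(mK), \]
in which $q/2-h$ corresponds to $M-A_K$. In the first, $\psi_H(\cT)$ converges to $\theta^-(\cT)$. In the second, $\psi(\cT)$ converges to $\widehat\theta(\cT)$.

Moreover, given finitely many transverse representatives of $K$, there is one diagram of $K$ whose spectral sequences have these properties for all of them.
\end{thm}

\noindent
This answers Question \ref{ques} over $\F$, and lets us study $\widehat\theta$ by computing Khovanov homology.

\begin{cor}\label{criteria}
Let $\slk$ be the self-linking number of $\cT$.
\begin{enumerate}[label=(\alph*)]
\item Suppose $\psi(\cT)\neq0$. If $\dim\Khr(K)=\dim\widehat{\HFK}(K)$, or if $\Khr^{h,\,2h+\slk+3}(K)=0$ for all $h\le-2$, then $\widehat\theta(\cT)\ne0$.
\item Suppose $\psi(\cT)=0$. If $\Khr^{h,\,2h+\slk+1}(K)=0$ for all $h\ge1$, then $\widehat\theta(\cT)=0$.
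\end{enumerate}
\end{cor}

\begin{cor}\label{negative}
Let $K$ be a nontrivial knot with a diagram whose crossings are all negative. Then $\widehat\theta$ vanishes for every transverse representative of $K$. Consequently, every braid with closure $K$ has fractional Dehn twist coefficient at most $1$.
\end{cor}

The construction deforms the cube obtained by iterating Manolescu's unoriented skein triangle \cite{Man}, which was studied in \cite{BL,BLS}. Allowing discs to cross the basepoints makes the Floer complexes curved. We impose linear relations on the basepoint weights which make the curvature a square, and add its square root to the differential. The axis enters through two extra basepoints in regions of the diagram. Dowlin \cite{Dow2} used basepoints of this kind to filter the oriented cube.

Our spectral sequence from $\Khr(K)$ has the same $E_2$ page and limit as Nahm's. We do not prove that the two agree, or that our later pages are independent of the diagram.

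Section 2 recalls the two homology theories and describes both transverse invariants in terms of the axis. Section 3 constructs the deformed cube. Section 4 computes its $E_1$ page and proves Theorem \ref{annular}. Section 5 proves Theorem \ref{main} and the corollaries.

\section{Background}

Let $D$ be a link diagram in $S^2$, and let $w,z$ be two points in its complement. The axis $U$ is the standard unknot meeting $S^2$ in $w$ and $z$.

\subsection{Khovanov Homology and the Annular Filtration}\label{khov}

Let $\CKh(D)$ be the cube of resolutions complex over $\F[H,T]$ for the Frobenius algebra
\[ V=\F[H,T,X]/(X^2+HX+T),\qquad \Delta(1)=X\otimes1+1\otimes X+H(1\otimes1) \]
of \cite{Kh}. Setting $T=0$ gives the Bar-Natan complex, and setting $H=T=0$ gives the Khovanov complex. If $D$ has a marked point, write $X_*$ for the action of $X$ there. This action is injective, and $\CKh(D)/X_*$ is the reduced Bar-Natan complex.

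A circle in a resolution is \emph{essential} if it separates $w$ from $z$. Number the essential circles starting from $w$. On the $i$th one use the basis
\[ g_+=1,\qquad g_-=\begin{cases}X+H& i\text{ odd},\\ X& i\text{ even}.\end{cases} \]
On the other circles use the basis $1,X$. The annular degree $k$ of a basis element is the number of factors $g_+$ minus the number of factors $g_-$.

Modulo $T$, the maps induced by cobordisms in the thickened annulus do not increase $k$ \cite{Akh}. Thus $k$ filters $\CKh(D)/T$. When $H=0$, the homology of the associated graded complex is the annular Khovanov homology $\AKh$ of \cite{APS}.

\subsection{Plamenevskaya's Invariant}

Suppose $D$ is a closed $N$-strand braid about $U$ representing $\cT$, with the marked point next to the region containing $w$. In the oriented resolution consider
\[ \sigma_0=g_-\otimes g_-\otimes\dots\otimes g_-,\qquad \zeta_0=1\otimes g_-\otimes\dots\otimes g_-. \]
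Then $\zeta_0$ is a cycle in $\CKh(D)/X_*$ of bidegree $(h,q)=(0,\slk+1)$. Its class is $\psi_H(\cT)$, and setting $H=0$ gives $\psi(\cT)$. Note that $X_*\sigma_0=T\zeta_0$.

\begin{defn}
A marked diagram $(D,w,z)$ \emph{presents} $\cT$ if it is related to such a closed braid diagram by Reidemeister moves which avoid $w$, $z$ and the marked point. We use these moves to transport $\psi_H(\cT)$ to $D$.
\end{defn}

\begin{lem}\label{psilemma}
Suppose $(D,w,z)$ presents $\cT$, and let $B\subset\CKh(D)/T$ be the subcomplex $k\le -N$.
\begin{enumerate}[label=(\alph*)]
\item The homology of $B$ is $\F[H]$. It lies in degree $h=0$, and $X_*$ acts on it by zero. All lower filtration levels are acyclic.
\item Suppose $\sigma,\zeta\in\CKh^0(D)$ and $\eta\in\CKh^{-1}(D)$ satisfy $d\eta=X_*\sigma+T\zeta$. Suppose that modulo $T$, both $\sigma$ and $\eta$ lie in $B$, and $\sigma$ is a cycle generating its homology. Then $\zeta$ represents $\psi_H(\cT)$ in $\CKh(D)/X_*$.
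\end{enumerate}
\end{lem}

\begin{proof}
The Reidemeister equivalences of \cite{BN} and their homotopies are given by cobordisms supported near the moves. They commute with $X_*$ and are filtered modulo $T$. We may therefore assume that $D$ is a closed braid.

Only the oriented resolution has $N$ essential circles, so $B=\F[H]\sigma_0$. This proves (a). In (b) we must have $\sigma=\sigma_0+T\sigma'$ and $\eta=T\eta'$. Dividing the equation by $T$ gives $\zeta=\zeta_0+X_*\sigma'+d\eta'$.
\end{proof}

\subsection{Link Floer Homology}

Consider an admissible multi-pointed Heegaard diagram for a link in $S^3$. Give each basepoint its own variable, which we call its \emph{weight}. Let $\CF(\al,\be)$ be the Floer complex counting all holomorphic discs with these weights.

Each component of the complement of $\al$ contains two basepoints. Let $W_{\al}$ be the sum, over these components, of the product of the two weights. Then
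\[ \partial^2=W_{\al}+W_{\be}, \]
and the homotopy type of this curved complex is an invariant of the multi-pointed link \cite{Zem}. With one pair of basepoints on each component the curvature vanishes, and we write $\CFL$ for the complex.

We will always give $w$ weight $T$ and $z$ weight $t$. The Alexander grading $A$ of $U$ is normalized so that $\widehat{\HFL}$ is symmetric, and we set $A(t)=1$ and $A(T)=-1$. We need the following standard facts.

\begin{enumerate}[label=(F\arabic*)]
\item \emph{Quasi-stabilization} \cite[Section 5]{Zem}. Let $K(a,b)$ have two generators, with an arrow $a$ in one direction and an arrow $b$ in the other. Adding an adjacent pair of basepoints to a component tensors the complex with $K(a,b)$. Here $a$ is the weight of one new basepoint plus the weight of a neighboring old basepoint of the same type, and $b$ is the same expression for the other new basepoint.

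\item \emph{Connected sums} \cite[Theorem 11.1]{OS2}. The complex $\CFL$ of a connected sum is the tensor product of the complexes over the two variables of the common component.

\item \emph{Two small links.} Let the component other than $U$ have weights $u,v$. The genus zero diagram for the two-component unlink gives the mapping cone of $uv+tT$. The genus zero diagram for a Hopf link gives four generators, with
\[ \partial r_-=u\,g_-+T g_+,\qquad \partial r_+=t\,g_-+v\,g_+,\qquad A(r_\pm)=A(g_\pm)=\pm\tfrac12. \]
For the Hopf link with the opposite linking number, $u$ and $v$ are exchanged.

\item \emph{Forgetting $L$} \cite[Proposition 7.1]{OS2}. Orient $L$, give its $z$-type basepoints weight $1$, and give all other basepoints of $L\cup U$ weight $0$. The homology is nonzero and is supported in $A=\epsilon\operatorname{lk}(L,U)/2$, for a universal sign $\epsilon$.
\end{enumerate}

A basepoint of weight $1$ has no effect on the differential. So when $t=1$ we may move $z$ next to $w$, which splits off the axis. By (F2) and (F3),
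\begin{equation}\label{forget}
\CFL(L\cup U)|_{t=1}\simeq \CFL(L)[T]\otimes\operatorname{Cone}(u_1v_1+T).
\end{equation}

\subsection{The Invariant $\theta$}

The class $\theta^-(\cT)$ has $M=\slk+1$ and $A_K=(\slk+1)/2$. It is not a torsion element of $\HFK^-(mK)$, and $\widehat\theta(\cT)$ is its image in $\widehat{\HFK}(mK)$ \cite{OST}.

Suppose $\cT$ is braided about $U$. Let $u$ and $v$ be the weights of the $z$-type and $w$-type basepoints on $K$. They have Maslov degrees $0$ and $-2$. Put
\[ \mathcal{C}=\CFL(m(K\cup U))|_{t=1,\,u=0}. \]
By \eqref{forget}, $H_*(\mathcal{C})=\HFK^-(mK)$. The complex $\mathcal{C}/T$ is filtered by $A$. Let
\[ j:H_*(\mathcal{C}/T)\to H_*(\mathcal{C}) \]
be the connecting map for multiplication by $T$.

\begin{thm}[{\cite[Sections 6 and 7]{BVV}}]\label{BVV}
Orient $K$ and $U$ as in \cite{BVV}, and take the lowest filtration level of $\mathcal{C}/T$ with nonzero homology. This homology is one-dimensional in its top Maslov grading. The inclusion into $\mathcal{C}/T$, followed by $j$, sends the generator to $\theta^-(\cT)$.
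\end{thm}

\begin{rem}
The statement in \cite{BVV} differs from this one in two ways. First, a free basepoint is removed there by destabilizing and projecting to the summand of lower Maslov grading. When $u=0$ the stabilized complex is the cone of $T$, so this projection is $j$.

Second, the axis there has another pair of basepoints, with weights $T',t'$, and both free basepoints are removed. By (F1), when $t=t'=1$ the extra pair replaces the complex by the cone of $T+T'$. The source of this cone has lower Alexander grading, so it carries the homology of the lowest level. The connecting map for $T'$ identifies it with the homology used above.
\end{rem}

\section{A Deformation of the Unoriented Cube}

Assume that $D$ is a connected diagram of $L$ with $n\ge1$ crossings.

\subsection{The Heegaard Diagram}\label{diagram}

Our Heegaard surface is $S^2$. Choose a small disc $\Delta_c$ around each crossing $c$, and put a basepoint on each of the four half-edges inside it. Let $P$ be the set of these $4n$ points, and let $x_p$ be the weight of $p\in P$. Each edge of $D$ gives an arc joining two points of $P$. Let $\al$ consist of the boundaries of thin neighborhoods of these $2n$ arcs.

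Label the points in $\Delta_c$ cyclically by $p_1,\dots,p_4$, so that the $0$-resolution joins $p_1$ to $p_2$. Let $\gamma_c^0$ encircle the segment $p_1p_2$, and let $\gamma_c^1$ encircle the segment $p_2p_3$. In a neighborhood of these segments, let $\gamma_c^\infty$ encircle an arc from $p_1$ to $p_3$. The neighborhood with $p_1,p_2,p_3$ removed is a four-holed sphere. We arrange the three curves in it as in \cite[Section 3]{Man}: any two meet twice, and they cut out four triangles without basepoints.

The arc from $p_1$ to $p_3$ can pass on either side of $p_2$. The two choices give the two possible crossings, and they orient the four triangles oppositely. We take the choice for which the triangles are holomorphic in the order $(\gamma^\infty_c,\gamma^0_c,\gamma^1_c)$.

Order the symbols by $\infty<0<1$. For $I\in\{\infty,0,1\}^n$, let $|I|$ be the number of steps from $(\infty,\dots,\infty)$ to $I$. Let $\be_I$ consist of small translates of the curves $\partial\Delta_c$ and $\gamma_c^{I(c)}$, chosen so that any two translates of one curve meet twice. Then $(\al,\be_I)$ is a diagram for a link $L_I\cup U$.

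For $I\in\{0,1\}^n$, the link $L_I$ is the corresponding resolution of $D$. With the usual orientation conventions, $I=(\infty,\dots,\infty)$ gives $m(L\cup U)$; see also Remark \ref{mirror}.

Choose an area form, and isotope the curves away from the basepoints, so that each component of $S^2-\al$ and of $S^2-\be_I$ has area one. Every periodic domain is an integer combination of these components. Its area is therefore half of its total multiplicity at the basepoints, and the multi-diagram is admissible.

Let $\mu_k$ denote the polygon maps, counted with weights. They satisfy the $A_\infty$ relations, except that boundary degenerations contribute the curvature to $\mu_1^2$.

\subsection{The Ground Ring}

For an arc $e$ with endpoints $p,p'\in P$, put $h_e=x_p+x_{p'}$. Divide the $2n$ edges of $D$ into $n$ pairs in any way. Let $\Lambda\subset\F^P$ be the subspace defined by
\[ \sum_{p\in\Delta_c}x_p=0\ \text{ for each crossing }c,\qquad h_e+h_{e'}=0\ \text{ for each pair }\{e,e'\}. \]
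Let $R$ be the quotient of $\F[x_p:p\in P]$ by these linear forms.

Each $x_p$ occurs in exactly one equation of each kind. Since $D$ is connected, the only dependence among the $2n$ equations is that their sum vanishes. Hence
\[ \dim\Lambda=2n+1. \]
We fix a marked edge $e_*$ and put $H=h_{e_*}\in R$.

\begin{lem}
For each $I$ there is a unique linear form $\lambda_I\in R$ with $\lambda_I^2=W_{\al}+W_{\be_I}$.
\end{lem}

\begin{proof}
The terms $tT$ cancel, leaving a quadratic form on $\F^P$. Its polarization is
\[ \sum_e h_e(x)h_e(y), \]
where $e$ runs over the $2n$ edges and the $2n$ arcs of $L_I$ at the crossings. Indeed, the diagonal terms $x_py_p$ in this sum each occur twice.

On $\Lambda$, paired edges have equal $h_e$, and so do the two arcs at a crossing. The polarization therefore vanishes on $\Lambda$. A quadratic form over $\F$ with no cross terms is the square of a unique linear form.
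\end{proof}

From now on all Floer complexes have coefficients in $R[t,T]$. Define
\[ \tilde\mu_1=\mu_1+\lambda_I\ \text{ on }\CF(\al,\be_I),\qquad \tilde\mu_1=\mu_1+\lambda_I+\lambda_J\ \text{ on }\CF(\be_I,\be_J). \]
Then $\tilde\mu_1^2=0$. The other $A_\infty$ relations still hold with $\tilde\mu_1$ in place of $\mu_1$, because each $\lambda_I$ enters each relation twice. Write $C_I$ for the chain complex $(\CF(\al,\be_I),\tilde\mu_1)$.

\subsection{The Complex at a Vertex}

Suppose $L_I$ has $l$ components. Orient it, so that the points of $P$ alternate in type along each component. Let $Z_I\subset\F^P$ be the subspace on which basepoints of the same type on the same component have equal weights. It has coordinates $u_1,v_1,\dots,u_l,v_l$.

On $Z_I$, the equation at a crossing says that $u_i+v_i$ is the same for the two strands there. Since $D$ is connected, $Z_I\cap\Lambda$ is the subspace on which all the $u_i+v_i$ equal $H$. It has dimension $l+1$, and its coordinate ring
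\[ R_I=\F[u_1,\dots,u_l,H] \]
is a quotient of $R$.

\begin{lem}\label{koszul}
There is an $R[t,T]$-linear quasi-isomorphism
\[ C_I\longrightarrow \CFL(L_I\cup U)|_{v_i=u_i+H}. \]
Moreover, evaluating $C_I$ at a point of $\Lambda$ outside $Z_I$ gives a contractible complex.
\end{lem}

\begin{proof}
Let $m=2n-l$. By (F1), the curved complex is homotopy equivalent to
\[ \CFL(L_I\cup U)\otimes K(a_1,b_1)\otimes\dots\otimes K(a_m,b_m), \]
where the $a_i,b_i$ are a basis for the linear forms vanishing on $Z_I$. Homotopy equivalences are unaffected by adding the scalar $\lambda_I$ to both differentials. Hence $C_I\simeq\CFL(L_I\cup U)\otimes\mathcal{K}$, where $\mathcal{K}$ is the product of the $K(a_i,b_i)$ over $R$ with $\lambda_I$ added to its differential. We claim that $\mathcal K$ is a Koszul resolution of $R_I$.

Let $S$ be the $2^m$-dimensional vector space spanned by the generators of $\mathcal K$. For $x\in\F^P$, let $\Gamma(x)\in\operatorname{End}(S)$ be the differential of $\bigotimes K(a_i,b_i)$ evaluated at $x$. Then
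\[ [\Gamma(x),\Gamma(y)]=\sum_i a_i(x)b_i(y)+a_i(y)b_i(x), \]
and this bilinear form is nondegenerate on $\F^P/Z_I$.

The subspace $Z_I\cap\Lambda$ has codimension $m$ in $\Lambda$. Choose a basis $e_1,\dots,e_m$ for a complement, and let $y_1,\dots,y_m\in R$ be the dual linear forms vanishing on $Z_I\cap\Lambda$. Since $\lambda_I^2=\sum a_ib_i$, the form $\lambda_I$ also vanishes on $Z_I\cap\Lambda$. The differential of $\mathcal K$ is therefore
\[ \sum_{i=1}^m y_iD_i,\qquad D_i=\Gamma(e_i)+\lambda_I(e_i). \]
It squares to zero, so the $D_i$ commute and satisfy $D_i^2=0$.

By nondegeneracy there are vectors $f_i$ with $[\Gamma(f_i),D_j]=\delta_{ij}$. Applying the derivations $[\Gamma(f_i),\,\cdot\,]$ in turn to $D_1\cdots D_m$ gives the identity, so $D_1\cdots D_m\neq0$. Every nonzero ideal of $E=\F[D_1,\dots,D_m]/(D_i^2)$ contains this product. Thus $S$ contains a free $E$-module of rank one, and comparing dimensions gives $S\cong E$. So $\mathcal K$ is the Koszul complex of $y_1,\dots,y_m$, which proves the claim.

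Tensoring this finite resolution with the free complex $\CFL(L_I\cup U)$ gives the quasi-isomorphism. At a point outside $Z_I$, some $y_i$ is nonzero and $\mathcal K$ is contractible.
\end{proof}

Both complexes in the lemma are free over the polynomial ring on $t$, $T$ and the two weights of $e_*$. The map therefore remains a quasi-isomorphism when we set $t$, $T$, $H$ or one of these weights equal to a constant.

\subsection{Gradings}

Give each $x_p$ degree $1$, give $T$ degree $2$, and give $t$ degree $0$. For a class of polygons $\phi$, let $\operatorname{ind}(\phi)$ be its Maslov index and $\operatorname{wt}(\phi)$ the degree of its weight.

Two classes with the same vertices differ by components of $S^2-\al$ and the $S^2-\be_I$. Each such component contributes $2$ to both quantities. So $\operatorname{ind}-\operatorname{wt}$ depends only on the vertices, and it is additive under splicing. Bigons then define a relative grading $\deg$ on each Floer complex, and $\tilde\mu_1$ has degree one.

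For $I<J$, call the generators of least degree in $\CF(\be_I,\be_J)$ \emph{minimal}. They use the usual top intersection point on each pair of translates. Where $I(c)\ne J(c)$ they use either point of $\gamma_c^{I(c)}\cap\gamma_c^{J(c)}$, since these two points are joined by a bigon containing one basepoint. Give the minimal generators degree $|J|-|I|$.

For $I<J<J'$, a union of small triangles gives a class with minimal vertices and $\operatorname{ind}=\operatorname{wt}=0$. By additivity, we can then normalize the gradings on the $C_I$ so that every $\mu_k$ has degree $2-k$.

To define the Alexander grading, join $z$ to $w$ by an arc missing $\al$, and return along an arc missing the discs $\Delta_c$. For a generator of $C_I$, let $A$ be the sum of the winding numbers of this closed curve around its coordinates, plus a constant independent of $I$. For a suitable orientation of the curve, a polygon with input $\mathbf x\in C_I$ and output $\mathbf y\in C_J$ satisfies $A(\mathbf x)-A(\mathbf y)=n_z-n_w$. Thus all the polygon maps preserve $A$. We will choose the constant in Lemma \ref{normalize}.

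The map in Lemma \ref{koszul} is homogeneous for both gradings.

\subsection{The Cube Complex}

When $J$ is an immediate successor of $I$, there are two minimal generators in $\CF(\be_I,\be_J)$. Let $s_{IJ}$ be their sum.

\begin{lem}\label{MC}
The elements $s_{IJ}$ have the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\tilde\mu_1(s_{IJ})=0$.
\item If $J'$ is two steps above $I$, then $\sum_{I<J<J'}\mu_2(s_{IJ},s_{JJ'})=0$.
\item For $k\ge3$, the map $\mu_k$ vanishes on every composable sequence of these elements.
\end{enumerate}
\end{lem}

\begin{proof}
The points $w$ and $z$ lie in the same region of the $\be$ curves, so $t$ and $T$ only appear here through $tT$.

For (a), we first compute with independent weights. Let $\mathbf a,\mathbf b$ be the minimal generators. The discs avoiding all basepoints are thin bigons, which cancel in pairs. Classes from a generator to itself have even index. Considering degrees, we find
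\[ \mu_1\mathbf a=Q\,\mathbf b,\qquad \mu_1\mathbf b=Q'\mathbf a \]
for linear forms $Q,Q'$. Number the four weights at the crossing so that $I$ pairs them as $12|34$ and $J$ as $13|24$. Then
\[ QQ'=W_{\be_I}+W_{\be_J}=(x_1+x_4)(x_2+x_3). \]
So $Q$ and $Q'$ are these two factors. They are equal in $R$, and taking square roots shows that both equal $\lambda_I+\lambda_J$. This gives (a).

In (b), the output has degree $2$, which is the least possible, so only triangles avoiding the basepoints contribute. If both steps occur at one crossing, the four triangles in the four-holed sphere cancel in pairs \cite[Section 3]{Man}. If they occur at different crossings, the count is a product of small-translate counts. Each of the two orders then gives the sum of the four minimal generators.

Part (c) is the grading argument of \cite{BL}. The output has degree $k+(2-k)=2$, while the target is supported in degrees at least $k$.
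\end{proof}

By Lemma \ref{MC} and the $A_\infty$ relations, the formula
\[ \partial\mathbf x=\tilde\mu_1\mathbf x+\sum_{k\ge 1}\ \sum_{I=I_0<\dots<I_k}\mu_{k+1}(\mathbf x,s_{I_0I_1},\dots,s_{I_{k-1}I_k}),\qquad \mathbf x\in C_I, \]
defines a differential on $\bigoplus_IC_I$. The inner sum is over chains of immediate successors. This differential has degree one and preserves $A$. Every product of subintervals of $\{\infty,0,1\}$ gives a subquotient complex.

\begin{defn}
Let $C(D)$ be the subcomplex indexed by $\{0,1\}^n$. Let $\cF^p$ be the sum of the vertices of Khovanov homological degree at least $p$.
\end{defn}

\begin{lem}\label{triangle}
If $I_\infty<I_0<I_1$ differ at a single crossing, then the subquotient $C_{I_\infty}\oplus C_{I_0}\oplus C_{I_1}$ is contractible.
\end{lem}

\begin{proof}
Setting all variables to zero gives the iterated mapping cone of Manolescu's maps $\mu_2(\cdot,s)$ and $\mu_3(\cdot,s,s)$. He proves in \cite[Section 3]{Man} that these maps, and their cyclic analogues, satisfy the hypotheses of the triangle detection lemma \cite[Lemma 4.2]{OS1}. That lemma makes the iterated cone acyclic.

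The polygon counts in his proof involve only the $\be$ curves. They require the configuration in the four-holed sphere, small translates of the other curves, and a basepoint in every region other than the four triangles and the thin regions between translates. Our diagram has these properties.

Every variable has degree one for the grading $\deg+A$. After canceling all invertible entries of the differential, we are left with a finitely generated free complex whose differential vanishes modulo the variables. Its reduction is acyclic, so it has rank zero.
\end{proof}

\begin{thm}\label{total}
The complex $C(D)$ is quasi-isomorphic over $R[t,T]$ to
\[ \CFL(m(L\cup U))|_{v_i=u_i+H}. \]
\end{thm}

\begin{proof}
We argue as in \cite[Section 4]{OS1}. Let $X_i$ be the subquotient indexed by $\{0,1\}^i\times\{\infty\}^{n-i}$. The differential gives a map $X_i\to X_{i+1}$. Its cone is filtered by the complexes of Lemma \ref{triangle}, so the map is a quasi-isomorphism. Now $X_n=C(D)$, and Lemma \ref{koszul} identifies $X_0$.
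\end{proof}

\begin{lem}\label{normalize}
The constant in the definition of $A$ can be chosen so that $A$ is the symmetric Alexander grading on every $C_I$.
\end{lem}

\begin{proof}
On each $C_I$ the two gradings differ by a constant. It suffices to show that these constants agree for a triple $I_\infty,I_0,I_1$.

In one of the three links, say $L_I$, the two strands at the crossing belong to different components. Let $L_J$ be either of the others. We can orient $L_I$ and $L_J$ compatibly away from the crossing. Let $\xi\in\Lambda$ give weight $1$ to the resulting $z$-type basepoints and weight $0$ to the rest. Evaluate at $\xi$ and set $t=T=0$.

In the third link, an arc at the crossing joins two points of equal weight, while $H(\xi)=1$. Its complex is therefore contractible by Lemma \ref{koszul}. By Lemma \ref{triangle}, the remaining two complexes have isomorphic $A$-graded homology. Since $L_I$ and $L_J$ have the same linking number with $U$, (F4) shows that their constants agree.
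\end{proof}

\section{The Annular Spectral Sequence}

\subsection{The Homology of a Resolution}

Let $I\in\{0,1\}^n$. The link $L_I\cup U$ is a connected sum along $U$ of Hopf links and two-component unlinks. By Lemma \ref{koszul}, (F2) and (F3), the homology of $C_I$ is a tensor product over $\F[H,t,T]$ with one factor for each circle. Writing $v=u+H$, the factors are
\[ \frac{\F[u,H,t,T]}{(uv+tT)}\qquad\text{and}\qquad \frac{\F[u,H,t,T]\langle g_+,g_-\rangle}{(ug_-+Tg_+,\ tg_-+vg_+)} \]
for inessential and essential circles respectively. Both are free of rank two over $\F[H,t,T]$, with bases $1,u$ and $g_+,g_-$. In particular, specializing $H$, $t$ and $T$ commutes with taking the homology of a vertex.

A checkerboard coloring of $D$ orients the edges as the boundary of the black regions, and this orients every resolution. On each circle, let $X$ be the common weight of the basepoints at the heads of the edges.

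When $t=1$, both factors become the algebra $V$ of Section \ref{khov}. On an essential circle, $g_+=1$, and $g_-$ is $X$ or $X+H$ according to the direction in which the circle winds around $U$. These directions alternate from one essential circle to the next. The direction of the first is determined by the color of the region containing $w$. We choose the coloring so that $g_-=X+H$ on the first circle.

The resulting basis is the one in Section \ref{khov}, and by Lemma \ref{normalize} its elements satisfy $k=2A$.

\subsection{The Edge Maps}

\begin{lem}\label{E1}
The $E_1$ page of $C(D)|_{t=1}$ is the complex $\CKh(D)$, and $\deg$ agrees with $h-q/2$ up to a constant.
\end{lem}

\begin{proof}
Each edge map $\varphi$ is homogeneous and linear over $R[T]$, and its source is cyclic. It is therefore determined by $\varphi(1)$.

For a merge, $\varphi$ is the multiplication map times a homogeneous element $f$. For a split into circles with variables $X_1,X_2$, the element $\varphi(1)$ is annihilated by $X_1+X_2$. The target is obtained from the source by adjoining $X_2$ subject to
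\[ (X_2+X_1)(X_2+X_1+H)=0. \]
So $\varphi(1)=f\cdot(X_1+X_2+H)$, and $\varphi$ is the comultiplication times a homogeneous element $f$. We must show that $f=1$ in both cases.

Set $H=T=0$, and suppose the two resolutions have $r$ and $r+1$ circles. By Lemma \ref{triangle}, the cone of the edge computes the homology associated to a diagram with one crossing. That diagram is an $r$-component unlink in $S^3$. By Lemma \ref{koszul} and \eqref{forget}, this homology has dimension $2^r$. Hence
\[ 2^{r+1}+2^r-2\operatorname{rank}\varphi=2^r, \]
and $\varphi$ has the maximal rank $2^r$. This is impossible if $f$ is zero or has positive degree, so $f=1$.

Both $\deg$ and $h-q/2$ give degree one to $X$, $H$ and the edge maps, and degree two to $T$. They therefore differ by a constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{annular}]
Choose a connected diagram with at least one crossing, and set $H=T=0$. The $E_1$ page is free over $\F[t]$. Its differential preserves $A$ and becomes the Khovanov differential at $t=1$. So the coefficient from a basis element of degree $k$ to one of degree $k'$ is the Khovanov coefficient times $t^{(k-k')/2}$.

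Setting $t=0$ leaves the part which preserves $k$, and thus $E_2=\AKh(L)$. By Theorem \ref{total}, the spectral sequence converges to $\HFL^\circ(m(L\cup U))$.

The complex for $\widehat{\HFL}$ is obtained by taking the cones of $u_1,\dots,u_l$ in turn. Each cone at most doubles the dimension in each grading $A$. Finally, the dimensions of $\widehat{\HFL}$ in these gradings are unchanged by mirroring.
\end{proof}

Now let $L=K$ be a knot, and let $X_*$ be the weight at the head of the marked edge. Since $X_*$ acts injectively on $\CKh(D)$, the filtered complex
\[ \overline C(D)=C(D)|_{t=1,\,X_*=0} \]
has $E_2=\BNr(K)$. Its homology is $\HFK^-(mK)$ by Theorem \ref{total} and \eqref{forget}. Setting $H=0$ gives a spectral sequence from $\Khr(K)$ to $\widehat{\HFK}(mK)$. On the limit, $\deg$ agrees with $A_K-M$ up to a constant. These are the spectral sequences of Theorem \ref{main}. They do not depend on the position of $z$.

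\begin{rem}\label{mirror}
The same local rule is used at every crossing in Section \ref{diagram}. So the limit is either always the Floer homology of $K$ or always that of $mK$, and one example decides which. For the positive torus knot $T(3,4)$, the group $\Khr$ has ranks $4$ and $1$ in gradings $h-q/2=-3$ and $-2$. The group $\widehat{\HFK}$ has ranks $4$ and $1$ in gradings $A_K-M=3$ and $2$. Only the mirror is compatible with these gradings.
\end{rem}

\section{Relationship between the Transverse Invariants}

\subsection{The Limit of $\psi$}

The construction so far is symmetric in the two points of the axis. We now label them to agree with the orientation of $U$ in Theorem \ref{BVV}.

\begin{thm}\label{limit}
If $(D,w,z)$ presents $\cT$, then $\psi_H(\cT)$ converges to $\theta^-(\cT)$ in the spectral sequence of $\overline C(D)$.
\end{thm}

\begin{proof}
Write $C'=C(D)|_{t=1}$. Let $\cB\subset C'/T$ be the subcomplex spanned by the generators with $A\le-N/2$. Multiplying generators by powers of $t$ identifies $\cB$ with the summand $A=-N/2$ of $C(D)/T$. By Section 4, its $E_1$ page is the complex $B$ of Lemma \ref{psilemma}.

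Thus $E_2(\cB)=\F[H]$ is concentrated in filtration degree zero. It follows that $H_*(\cB)=\F[H]$, with $X_*$ acting by zero. The same argument shows that the lower levels are acyclic.

\medskip\noindent
\textbf{Step 1: The variable $u$ of Theorem \ref{BVV} is $X_*$.}
The two weights on the marked edge are $X_*$ and $X_*+H$. If $u=X_*+H$, then $H_*(\cB/u)=\F$ is a torsion module. By Theorems \ref{total} and \ref{BVV}, the class $\theta^-(\cT)$ would then be torsion, which it is not. So $u=X_*$ and $\overline C(D)=C'/u$.

\medskip\noindent
\textbf{Step 2: The top class of $\cB/u$.}
Choose a homogeneous cycle $a\in\cF^0\cB$ whose leading term generates $E_2(\cB)$. The cycle $ua$ vanishes in $E_2$, and $E_2$ is zero in positive filtration degrees. Solving one filtration degree at a time, we find a homogeneous $y\in\cF^{-1}\cB$ with $\partial y=ua$.

There is an exact sequence
\[ 0\to H_*(\cB)\to H_*(\cB/u)\to H_*(\cB)\to0, \]
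in which $[a]$ generates the submodule and $[y]$ maps to the generator of the quotient. By Theorem \ref{total}, this sequence can be computed from $\CFL(m(K\cup U))$, so it carries the Maslov grading.

The first map preserves the Maslov grading. The second lowers it by one, because $u$ has Maslov degree zero. Hence the class of top Maslov grading maps to the generator of the quotient. It is homogeneous for $\deg$, so it is $[y]$ or $[y]+[a]$. By Theorem \ref{BVV},
\begin{equation}\label{thetaj}
\theta^-(\cT)=j[y]\qquad\text{or}\qquad\theta^-(\cT)=j[y]+j[a].
\end{equation}

\medskip\noindent
\textbf{Step 3: The leading term.}
The map $E_1(C')\to E_1(C'/T)$ is onto, so cycles in the associated graded complex of $C'/T$ lift to cycles in that of $C'$. We can therefore choose homogeneous lifts $\tilde a\in\cF^0C'$ and $\tilde y\in\cF^{-1}C'$ with $\partial\tilde a\in\cF^1$ and $\partial\tilde y\in\cF^0$. Then
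\[ \partial\tilde y=u\tilde a+Tb,\qquad \partial\tilde a=Tb' \]
for some $b\in\cF^0$ and $b'\in\cF^1$, and $\partial b=ub'$. In $C'/u$, the elements $b$ and $b'$ are cycles representing $j[y]$ and $j[a]$.

Let $\sigma,\eta,\zeta\in E_1(C')=\CKh(D)$ be the leading terms of $\tilde a,\tilde y,b$, in filtration degrees $0,-1,0$. The first equation above gives
\[ d\eta=X_*\sigma+T\zeta. \]
Modulo $T$, both $\sigma$ and $\eta$ lie in $B$, and $\sigma$ generates its homology. By Lemma \ref{psilemma}(b), $\zeta$ represents $\psi_H(\cT)$. Since $b'\in\cF^1$, both $b$ and $b+b'$ have leading term $\zeta$. By \eqref{thetaj}, one of them represents $\theta^-(\cT)$.
\end{proof}

\subsection{Several Transverse Representatives}

\begin{lem}\label{common}
Let $\cT_1,\dots,\cT_r$ be transverse representatives of an oriented knot $K$. There is a marked diagram $D$ of $K$, with points $w,z_1,\dots,z_r$, such that $(D,w,z_i)$ presents $\cT_i$ for every $i$.
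\end{lem}

\begin{proof}
Put $w$ at infinity, so that axes are vertical lines in $\mathbb{R}^3$. Draw each $\cT_i$ as a closed braid in a large ball $Q$, and pull its marked edge horizontally out of $Q$. We may assume that the $r$ knots agree outside $Q$.

Isotopies supported in $Q$ carry them all to one knot $K$. These isotopies carry the axes to curves $U_1,\dots,U_r$, each of which meets $Q$ in an unknotted arc. After a small perturbation, the $U_i$ are disjoint in $\mathbb{R}^3$ and vertical outside $Q$.

Now straighten these arcs one at a time. A generic isotopy of $U_i$ crosses the earlier axes finitely many times. Between these moments, extend it to an ambient isotopy of $Q$ which fixes the earlier axes and carries $K$ and the later axes along. The crossing changes between axes take place away from $K$, so none of this changes the isotopy class of any $K\cup U_j$.

At the end every $U_i$ is a vertical line, through some point $z_i$. Take $D$ to be a generic projection of $K$. The marked point has stayed outside the shadow of $Q$ throughout, so $(D,w,z_i)$ presents $\cT_i$.
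\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{limit} gives the statement about $\psi_H$, and setting $H=0$ gives the statement about $\psi$. (If a diagram has no crossings, we first add one by a Reidemeister move.)

The gradings $q/2-h$ and $M-A_K$ correspond up to a constant. The cycle constructed in Theorem \ref{limit} is homogeneous, and both $\psi_H$ and $\theta^-$ have grading $(\slk+1)/2$. So the constant is zero.

For the last statement, use the diagram of Lemma \ref{common}, and choose the Heegaard curves in the complement of all the $z_i$. The filtered complex $\overline C(D)$ is the same for each choice of $z_i$, and Theorem \ref{limit} applies to each.
\end{proof}

\subsection{Vanishing and Nonvanishing}

\begin{proof}[Proof of Corollary \ref{criteria}]
The differential $d_r$ raises $h$ by $r$ and lowers $q/2-h$ by one. So $\psi$ can only be hit from a bidegree with $h\le-2$ and $q=2h+\slk+3$. Under either hypothesis of (a), it is nonzero in $E_\infty$, and hence $\widehat\theta\ne0$.

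If $\psi=0$, then $\widehat\theta$ lies in $\cF^1\widehat{\HFK}(mK)$. Under the hypothesis of (b), this group vanishes in grading $M-A_K=(\slk+1)/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{negative}]
Take a negative diagram of $K$, and let $g>0$ be the genus of its canonical Seifert surface. Then $\Khr^{h}(K)=0$ for $h>0$. By Corollary \ref{criteria}(b), it suffices to show that $\psi(\cT)=0$.

For the mirror diagram, a cycle of degree $h=0$ in the reduced complex is annihilated by $X_i+X_j$ for all adjacent Seifert circles. It is then annihilated by every $X_i$, so it is a multiple of $1\otimes X\otimes\dots\otimes X$, which has $q=2g$. By duality, $\Khr^0(K)$ is supported in $q=-2g$. Thus $\psi(\cT)\ne0$ would force $\slk+1=-2g$.

Let $P_K(a,z)$ be the HOMFLY-PT polynomial, with skein relation $a^{-1}P_+-aP_-=zP_0$. Apply the Morton--Franks--Williams inequalities \cite{FW,Mor} to a braid for $\cT$ and to the negative diagram. They give
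\[ \slk+1\le\min\deg_aP_K\le\max\deg_aP_K\le-2g. \]
If $\slk+1=-2g$, then $P_K=a^{-2g}p(z)$. The identity $P_K(a,a^{-1}-a)=1$ now gives $p(a^{-1}-a)=a^{2g}$. The left side is invariant under $a\mapsto-a^{-1}$ and the right side is not. Hence $\psi(\cT)=0$, and so $\widehat\theta(\cT)=0$.

The last statement follows from Plamenevskaya's theorem \cite{Pl2} that $\widehat\theta$ is nonzero for the closure of a braid with fractional Dehn twist coefficient greater than $1$.
\end{proof}

\end{document}
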